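\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\U}{\mathfrak{U}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
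\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Sel}{Sel}

\title{Galois sections determined by two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a double cover of a rank one elliptic curve over $\Q$, with finite Tate--Shafarevich group and a branch point on each real component, a Selmer section which agrees with a rational point at two primes comes from that point.
Combining this with modularity, we prove the Section Conjecture for Selmer sections of the genus two curves $y^2=ax^6+b$ whenever $b>0$, the quotient $v^2=u^3+a^2b$ has analytic rank at most one, and $(a,b)$ satisfies an explicit condition at two primes.
Infinitely many of these curves have nontrivial rational points and a Jacobian with no quotient of rank zero.
\end{abstract}

\maketitle

\section{Introduction}\label{s:introduction}

Let $X$ be a proper hyperbolic curve over a number field $K$, and let $\Sec(X)$ be the set of conjugacy classes of sections of $\pi_1(X)\to G_K$.
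A section $s$ is \emph{Selmer} if at each finite place $v$ it is induced by a point $s_v\in X(K_v)$; this point is then unique.
Grothendieck's Section Conjecture asserts equality throughout the chain
\[
X(K)\subset \Sel(X)\subset \Sec(X).
\]
The second equality follows from the $p$-adic Section Conjecture, a proof of which was announced in \cite{openai_sc}.
What remains is the global problem of assembling the points $s_v$ into one rational point.

Stoll \cite{stoll} solved this problem for curves mapping nontrivially to an abelian variety whose Mordell--Weil and Tate--Shafarevich groups are finite.
All published cases known to us in which $X$ is proper and has a rational point come down to that situation, sometimes on an \'etale cover, as for the Fermat curves \cite{zhou}.
For a general curve it is not even known that finitely many of the $s_v$ determine $s$.
Porowski \cite{porowski2025,porowski2026} proved that $s$ is determined by the reductions of the $s_v$ on any set of places of strongly positive density, and on certain sets of density zero, and he poses the problem of showing that every infinite set will do.

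In this paper we ask how much local information is needed to identify a Selmer section with a given rational point, when the curve lies over an elliptic curve of positive rank.

\begin{definition}\label{s1:def:really_branched}
A double cover $\pi\colon X\to E$ of an elliptic curve over $\Q$ is \emph{really branched} if every connected component of $E(\R)$ contains a branch point.
\end{definition}

Our first theorem says that in rank one two primes are enough. Nothing is assumed about the Prym variety of $\pi$.

\begin{theorem}\label{s1:thm:two_primes}
Let $\pi\colon X\to E$ be really branched. Assume that $E(\Q)$ has rank one, with a generator $Q$ modulo torsion, and that the Tate--Shafarevich group of $E$ is finite.
Let $s\in\Sel(X)$ and $x_0\in X(\Q)$, and let $p\ne q$ be primes. Then $s$ is the section of $x_0$ in each of the following cases:
\begin{enumerate}[(i)]
\item $s_p=x_0$ and $s_q=x_0$;
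\item for every $n\ge1$ there is a prime $\ell$ of good reduction such that $s_\ell\equiv x_0 \bmod \ell$ and the order of $Q$ modulo $\ell$ is divisible by $(pq)^n$.
\end{enumerate}
\end{theorem}

The set of primes in $(ii)$ can be as sparse as one likes, by the existence of primitive divisors \cite{silverman_wieferich}.

To use $(i)$ we must show that some local points of a section are rational. We do this for the genus two curves
\[
X_{a,b}\colon y^2=ax^6+b,\qquad a,b\in\Q^\times .
\]

\begin{definition}\label{s1:def:special}
A prime $q$ is \emph{special} for $(a,b)$ if one of the following holds:
\begin{enumerate}[(i)]
\item $q\equiv 5 \bmod 6$ and $v_q(a/b)$ is not divisible by $6$;
\item $q=3$ and $a/b$ is not a cube in $\Q_3$;
\item $q=2$ and none of $-3a$, $-3b$, $ab$ is a square in $\Q_2$.
\end{enumerate}
\end{definition}

The second theorem has no hypothesis on ranks.

\begin{theorem}\label{s1:thm:rational_at_special}
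Assume that $(a,b)$ has a special prime. Then for every $s\in\Sel(X_{a,b})$ there is a point $x_0\in X_{a,b}(\Q)$ such that $s_q=x_0$ for all special primes $q$.
\end{theorem}

Thus the image of $\Sel(X_{a,b})$ in $X_{a,b}(\Q_q)$, which is finite by the theorem of Betts and Stix \cite{betts_stix}, is exactly $X_{a,b}(\Q)$.

The proof of Theorem~\ref{s1:thm:two_primes} has two ingredients.
One is Hilbert reciprocity, used to produce an inert prime from a sign at a real place. This device goes back to Elkies \cite{elkies1987}, and related arguments for elliptic divisibility sequences appear in \cite{cornelissen_zahidi,elliptic_sieve}.
The other is Furstenberg's theorem on multiplicative semigroups \cite{furstenberg}, which lets us prescribe the sign and is the reason for having two primes.

For Theorem~\ref{s1:thm:rational_at_special} we regard $X_{a,b}$ as a twisted Shimura curve.
Applying modularity to sections is an idea of Helm and Voloch \cite{helm_voloch}; see also \cite{pvz,steklov}, and \cite{alpoge} for hypergeometric families of abelian varieties in effective Diophantine problems.
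Modularity yields a global abelian variety with the right Tate modules, but this alone does not locate the points $s_v$, because Tate's isogeny theorem fails over $p$-adic fields.
We use the fact that it does hold at a supercuspidal prime; compare \cite{volkov} for elliptic curves.

Together the two theorems give our main result. Write $E_k$ for the elliptic curve $v^2=u^3+k$.

\begin{theorem}\label{s1:thm:section_conjecture}
Assume that $b>0$, that $E_{a^2b}$ has analytic rank at most one, and that $(a,b)$ has two special primes.
Let $X$ be $X_{a,b}$, or any proper curve over $\Q$ with a nonconstant map to $X_{a,b}$. Then
\[
\Sel(X)=X(\Q).
\]
In particular, reduction on any infinite set of primes is injective on $\Sel(X)$. Granting \cite{openai_sc}, the Section Conjecture holds for $X$.
\end{theorem}

For example, the theorem applies to $y^2=d^3x^6+5$ for every $d\in\Q^\times$, and to the plane curve $x^6+4y^6=5z^6$.
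For infinitely many $d$ modulo squares the first curve has a point with $xy\neq0$ and its Jacobian has no quotient of rank zero (Corollary~\ref{s7:cor:examples}).

We do not settle the Section Conjecture, or Porowski's problem, for arbitrary curves.
The rank one hypothesis and the real branch points are both essential to our argument.
The preprint \cite{openai_sc} is used only to pass from $\Sel(X)$ to $\Sec(X)$.

The paper is arranged as follows.
Section~\ref{s:selmer} collects standard facts about Selmer sections.
Section~\ref{s:reciprocity} constructs inert primes, and Section~\ref{s:criterion} uses them to prove Theorem~\ref{s1:thm:two_primes}.
In Section~\ref{s:surfaces} we attach Galois representations and local abelian varieties to a section of a twisted Shimura curve, and in Section~\ref{s:rationality} we show that such a section is rational at its supercuspidal primes.
Section~\ref{s:application} treats the curves $X_{a,b}$ and proves Theorems~\ref{s1:thm:rational_at_special} and~\ref{s1:thm:section_conjecture}.

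\section{Selmer sections}\label{s:selmer}

In this section we fix notation and record two known lemmas.
For a geometrically connected curve or stack $Y$ over a number field we write $\Pi_Y$ for its fundamental group and $\Delta_Y$ for the geometric fundamental group.
For each place $v$ we fix an embedding of algebraic closures, hence a decomposition group $G_v$.
A section is \emph{geometric} if it comes from a rational point.
At a real place every section of a proper hyperbolic curve is induced by a real point \cite[Corollary 3.13]{mochizuki}, so a Selmer section comes from a local point at every place.

\begin{lemma}\label{s2:lem:finite_support}
Let $X$ be a proper hyperbolic curve over $K$ and let $s\in\Sel(X)$.
Suppose that there are a finite extension $L/K$ and a finite closed subscheme $Z\subset X_L$ such that $s_w\in Z(L_w)$ for a set of places $w$ of $L$ of density one. Then $s$ is geometric.
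\end{lemma}

\begin{proof}
Suppose first that $L=K$, and let $X'\to X$ be a finite \'etale cover to which $s$ lifts.
The local points of the lift survive finite abelian descent and lie over the $s_w$.
By \cite[Theorem 8.2]{stoll}, in the density one form given in \cite[\S3]{stoll_errata}, the curve $X'$ has a $K$-point over $Z$.
Since $Z(K)$ is finite, compactness shows that one of its points induces $s$; see \cite[Lemma 2.2 and Proposition 2.4]{zhou}.

In general this shows that $s|_{G_L}$ comes from a point of $X(L)$. Then every $s_v$ lies in the corresponding closed point of $X$, and the first case applies.
\end{proof}

It follows that if $X'\to X$ is nonconstant and $\Sel(X)=X(K)$, then $\Sel(X')=X'(K)$.

For an elliptic curve $E$ over $\Q$ put $\widehat{E(\Q)}=E(\Q)\otimes\Zhat$. The groups $E(\Q_\ell)$ are profinite, so there are natural maps $\widehat{E(\Q)}\to E(\Q_\ell)$.

\begin{lemma}\label{s2:lem:kummer}
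Let $\pi\colon X\to E$ be a morphism to an elliptic curve over $\Q$ with finite Tate--Shafarevich group, and let $s\in\Sel(X)$.
Then there is an element $P\in\widehat{E(\Q)}$ whose image in $E(\Q_\ell)$ is $\pi(s_\ell)$ for every prime $\ell$.
\end{lemma}

\begin{proof}
The section $\pi\circ s$ defines a class in $\varprojlim_n H^1(\Q,E[n])$, which at each place is the Kummer class of a local point.
So it lies in the inverse limit of the $n$-Selmer groups, which is $\widehat{E(\Q)}$ by the finiteness assumption.
Finally, the Kummer map $E(\Q_\ell)\to\varprojlim_n H^1(\Q_\ell,E[n])$ is injective.
\end{proof}

\section{Torsion points and reciprocity}\label{s:reciprocity}

In this section we find inert primes modulo which a multiple of a given rational point meets a given real torsion point. The main result is Proposition~\ref{s3:prop:inert}.

Let $E$ be an elliptic curve over $\Q$, given by a short Weierstrass equation with integer coefficients, and write $\wp(Z)$ for the abscissa of a point $Z\ne O$.
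Let $w$ be an odd place of a number field $L$ at which the equation has good reduction. For nonzero $Z\in E(L)$ put
\[
d_w(Z)=\tfrac12\max\bigl(0,-w(\wp(Z))\bigr).
\]
This is an integer, and it is positive if and only if $Z\equiv O \bmod w$.
When $Z_1$, $Z_2$ and $Z_1\pm Z_2$ are nonzero, the quasi-parallelogram law for local heights \cite[Chapter VI]{silverman_advanced} reads
\begin{equation}\label{s3:eq:parallelogram}
d_w(Z_1+Z_2)+d_w(Z_1-Z_2)=2d_w(Z_1)+2d_w(Z_2)+w\bigl(\wp(Z_1)-\wp(Z_2)\bigr).
\end{equation}

We will also need the following theorem.

\begin{theorem}[Furstenberg, {\cite[Theorem IV.1]{furstenberg}}]\label{s3:thm:furstenberg}
Let $m_1,m_2\ge2$ be multiplicatively independent integers and let $\theta$ be irrational. Then the numbers $m_1^im_2^j\theta$, for $i,j\geq 0$, are dense in $\R/\Z$.
\end{theorem}

Fix a point $Q\in E(\Q)$ of infinite order and two distinct primes $p,q$.
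Let $e\in\Zhat$ be the idempotent with components $0$ at $p$ and $q$ and $1$ at all other primes.
Choose an isomorphism of Lie groups $E(\R)\cong \R/\Z\times\pi_0$, where $\pi_0$ has order at most two.
Write $Q=(\theta,\epsilon)$ with $\theta\in\R$; the number $\theta$ is irrational.
Let $C$ be the component of $E(\R)$ with second coordinate $e\epsilon$.
We call a torsion point \emph{exceptional} if it is killed by $\#E(\Q_p)_{\rm tors}\cdot\#E(\Q_q)_{\rm tors}$. There are finitely many exceptional points.

\begin{proposition}\label{s3:prop:inert}
Let $T\in C$ be a nonexceptional torsion point and put $L=\Q(T)\subset\R$. Let $c\in L$ be negative and let $m\geq 1$ be prime to $pq$.
Then infinitely many places $w$ of $L$ have the following two properties:
\begin{enumerate}[(i)]
\item $c$ is a unit at $w$ and is not a square modulo $w$;
\item $rQ\equiv T \bmod w$ for some integer $r=p^iq^j$ with $r\equiv1 \bmod m$.
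\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be any finite set of finite places of $L$ which contains the even places, the places of bad reduction and the places where $c$ is not a unit.
It is enough to find one place $w\notin S$ satisfying $(i)$ and $(ii)$.
For distinct positive integers $r\equiv r' \bmod 2$ put
\[
Z_1=\tfrac{r+r'}{2}\,Q-T,\qquad Z_2=\tfrac{r-r'}{2}\,Q,\qquad \xi=\wp(Z_2)-\wp(Z_1).
\]
The points $Z_1$, $Z_2$, $Z_1+Z_2=rQ-T$ and $Z_1-Z_2=r'Q-T$ have infinite order, so $\xi\in L^\times$.
We will choose $r$ and $r'$ so that $\xi$ is a square at every place in $S$ and is negative at exactly one real place.

We begin with the places in $S$. Let $w\in S$ lie over $\ell$.
Then $eQ\neq T$ in $E(L_w)$. Indeed, if $\ell\ne p,q$, then $eQ$ has the same nonzero $\ell$-adic logarithm as $Q$, so it has infinite order.
If $\ell\in\{p,q\}$, then $eQ\in E(\Q_\ell)$, whereas $T\notin E(\Q_\ell)$ because $T$ is not exceptional.
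Now let $r$ and $r'$ tend to $e$ in $\Zhat$. Then $Z_1\to eQ-T\ne O$ and $Z_2\to O$ in $E(L_w)$.
So $\wp(Z_1)$ stays bounded, while $\wp(Z_2)=z^{-2}(1+o(1))$, where $z\to0$ is the usual formal parameter of $Z_2$.
Hence there is an integer $M$, divisible by $4m$, such that $\xi$ is a square in $L_w$ for all $w\in S$ as soon as
\begin{equation}\label{s3:eq:congruence}
r\equiv r'\equiv e \bmod M .
\end{equation}

Next we consider the real places.
If $k$ is sufficiently divisible, every integer $p^{ki}q^{kj}$ with $i,j\ge1$ is congruent to $e$ modulo $M$.
Write $T=(\tau,e\epsilon)$ with $\tau\in\R$.
By Theorem~\ref{s3:thm:furstenberg}, applied to $(pq)^k\theta/2$, we can choose $r$ and $r'$ of this form with
\[
r\theta/2\equiv \tau/2+\delta,\qquad r'\theta/2\equiv\tau/2-\delta' \pmod 1,
\]
where $\delta,\delta'>0$ are as small as we wish.
By \eqref{s3:eq:congruence} the integer $(r-r')/2$ is even and $(r+r')/2\equiv e \bmod 2$. Therefore
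\[
Z_1=(\delta-\delta',0),\qquad Z_2=(\delta+\delta',0)
\]
in $E(\R)$.
On the identity component, $\wp$ is even and decreases strictly from $+\infty$ on $(0,\frac12]$.
As $|\delta-\delta'|<\delta+\delta'$, we get $\xi<0$ at the given real place of $L$.
For any other real embedding $\sigma$ of $L$ we have $\sigma T\neq T$, and $\sigma Z_1=Z_1+T-\sigma T$ is close to $T-\sigma T\ne O$.
So $\wp(\sigma Z_1)$ is bounded while $\wp(Z_2)$ is large, and $\sigma\xi>0$ once $\delta$ and $\delta'$ are small.

Since $c<0$, the product of the Hilbert symbols $(c,\xi)_w$ over the infinite places and the places in $S$ equals $-1$.
By Hilbert reciprocity there is a finite place $w\notin S$ with $(c,\xi)_w=-1$.
This place is odd and $c$ is a unit there, so $c$ is a nonsquare modulo $w$ and $w(\xi)$ is odd.
By \eqref{s3:eq:parallelogram} the sum $d_w(rQ-T)+d_w(r'Q-T)$ is odd, so $rQ$ or $r'Q$ is congruent to $T$ modulo $w$.
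Both $r$ and $r'$ are $1$ modulo $m$ by \eqref{s3:eq:congruence}.
\end{proof}

\section{A criterion for geometricity}\label{s:criterion}

In this section we prove Theorem~\ref{s1:thm:two_primes}. We first prove a statement about the Mordell--Weil sieve, which does not mention sections.
We keep the notation of Section~\ref{s:reciprocity}, and write $u_\ell\in\Z_\ell$ for the components of $u\in\Zhat$.

\begin{proposition}\label{s4:prop:sieve}
Let $\pi\colon X\to E$ be really branched. Let $Y\in E(\Q)$ and let $u\in\Zhat$ satisfy $u_p=u_q=0$.
Assume that for all but finitely many primes $\ell$ the reduction of $Y+uQ$ lies in $\pi(X(\F_\ell))$. Then $u=0$.
\end{proposition}

\begin{proof}
Write $\Q(X)=\Q(E)(\sqrt f)$. The function $f$ has odd order at some point of each component of $E(\R)$, so it is negative on a nonempty open subset of each component.

Suppose that $u\ne0$. The torsion points of $C$ form a coset of $\Q/\Z$, and $u(\Q/\Z)$ is an infinite, hence dense, subgroup of $\R/\Z$.
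So the points $Y+uT$, for torsion points $T\in C$, are dense in a component of $E(\R)$.
We may therefore choose a nonexceptional torsion point $T\in C$ such that $f$ is regular at $Y+uT$ and
\[
c=f(Y+uT)<0 .
\]
Note that $c\in L=\Q(T)$. Let $m$ be the largest divisor of the order of $T$ which is prime to $pq$.

Let $w$ and $r$ be as in Proposition~\ref{s3:prop:inert}.
Since $u_p=u_q=0$, we can write $u=ru'$ with $u'\in\Zhat$ and $u'_p=u'_q=0$.
The point $u'T$ is killed by $m$ and $r\equiv1 \bmod m$, so $uT=ru'T=u'T$. Hence
\[
Y+uQ=Y+u'(rQ)\equiv Y+uT \bmod w .
\]
For all but finitely many $w$, the fibre of $\pi$ over the reduction of $Y+uT$ is obtained by adjoining $\sqrt c$ to the residue field of $w$.
So for infinitely many $w$ the reduction of $Y+uQ$ does not lift to a point of $X$ over the residue field of $w$. This contradicts the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{s1:thm:two_primes}]
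Let $P\in\widehat{E(\Q)}$ be given by Lemma~\ref{s2:lem:kummer}. As $E(\Q)$ has rank one,
\[
P=\pi(x_0)+T_0+uQ
\]
for some torsion point $T_0\in E(\Q)$ and some $u\in\Zhat$.

In case $(i)$ we have $T_0+uQ=O$ in $E(\Q_p)$. Taking the $p$-adic logarithm gives $u_p=0$, and likewise $u_q=0$.
In case $(ii)$, let $n_0$ be the order of $T_0$. For each of the primes $\ell$ in question, the order of $Q$ modulo $\ell$ divides $n_0u$. So $(pq)^n$ divides $n_0u$ for all $n$, and again $u_p=u_q=0$.

The image of $P$ in $E(\Q_\ell)$ is $\pi(s_\ell)$ for every $\ell$, so Proposition~\ref{s4:prop:sieve} gives $u=0$.
Thus all the $s_\ell$ lie in one fibre of $\pi$, and $s$ is geometric by Lemma~\ref{s2:lem:finite_support}.
The corresponding rational point equals $x_0$ in $X(\Q_p)$ in case $(i)$, and is congruent to $x_0$ modulo infinitely many primes in case $(ii)$. In both cases it is $x_0$.
\end{proof}

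Betts, Kumpitsch and L\"udtke \cite{bkl} showed that $s_p$ lies in the Chabauty--Kim locus at $p$. They deduced that $\Sel(X)=X(\Q)$ if this locus equals $X(\Q)$ for a set of primes of density one.
For our curves finitely many primes suffice.

\begin{corollary}
Let $X$ be as in Theorem~\ref{s1:thm:two_primes}. If the image of $\Sel(X)$ in $X(\Q_p)$ equals $X(\Q)$ for more than $\#X(\Q)$ primes $p$, then $\Sel(X)=X(\Q)$.
\end{corollary}

\begin{proof}
By the pigeonhole principle, each Selmer section has the same rational local point at two of these primes.
\end{proof}

\section{Abelian varieties attached to a section}\label{s:surfaces}

In this section we attach two-dimensional Galois representations to a Selmer section of a twisted Shimura curve, and show that locally they come from abelian varieties.
For the moduli problem used below see \cite{buzzard}, and for its uniformization see \cite[\S3.1]{elkies1998}.

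Let $D$ be the quaternion algebra over $\Q$ generated by $\alpha,\beta$ with $\alpha^2=2$, $\beta^2=3$ and $\alpha\beta=-\beta\alpha$. It is indefinite, of discriminant $6$.
Fix a maximal order $\Oc$ containing $\alpha$ and $\beta$.
Conjugation by $\alpha$ and $\beta$ preserves $\Oc$ and generates a Klein four group $\Theta$, with
\[
\Aut(\Oc)=(\Oc^\times/\pm1)\rtimes\Theta\subset D^\times/\Q^\times .
\]
The classes of positive reduced norm form a subgroup $\Gamma\subset\Aut(\Oc)$, which is a triangle group of signature $(2,4,6)$.

Let $\Mc$ be the moduli stack over $\Q$ of abelian surfaces with an action of $\Oc$.
The group $\Theta$ acts on $\Mc$ by changing the action of $\Oc$; put $\Nc=[\Mc/\Theta]$.
The generic automorphism group of $\Nc$ is $\{\pm1\}$. Dividing it out gives a proper orbifold curve $\Tc$ over $\Q$, uniformized by $\Gamma$.
The coarse space of $\Tc$ has genus zero. The three orbifold points have different orders, so they are rational.
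We choose a coordinate $t$ in which the points of orders $2,4,6$ are $-2,2,\infty$.

Let $\U$ be a universal pro-\'etale cover of $\Nc$. It is a scheme over $\Qbar$, because $\Mc$ has finite \'etale covers which are curves.
The element $-1\in\Pi_\Nc$ acts trivially on $\U$, and $\U$ is also a universal cover of $\Tc$, with group $\Pi_\Tc=\Pi_\Nc/\pm1$.
The universal surface over $\U$ has a constant adelic Tate module $\Lambda$, free of rank one over $\widehat\Oc$.
For a geometric point $\tilde x$ of $\U$ we write $A_{\tilde x}$ for the fibre and identify its Tate module with $\Lambda$.

The group $\Pi_\Nc$ acts on the universal surface and on $\Lambda$. This action is semilinear over $\Oc$ through the natural map $\nu\colon\Pi_\Nc\to\Theta$.
Conjugation on $\End_\Oc(\Lambda)$ gives a homomorphism
\[
\rho=(\rho_\ell)_\ell\colon\Pi_\Tc\to\prod_\ell (D\otimes\Q_\ell)^\times/\Q_\ell^\times ,
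\]
whose restriction to $\Gamma\subset\Delta_\Tc$ is the natural inclusion.

\begin{definition}
A \emph{congruence curve} is a geometrically connected curve $X$ over $\Q$ with a finite \'etale map $X\to\Tc$ such that $\Delta_X$ contains the kernel of $\rho|_{\Delta_\Tc}$.
\end{definition}

Such a curve is proper and hyperbolic. Fix one, and fix a homomorphism $s\colon G_\Q\to\Pi_X$ representing a Selmer section.
Let $\widetilde G\subset\Pi_\Nc$ be the preimage of $s(G_\Q)$. It is a central extension of $G_\Q$ by $\{\pm1\}$.
The following twisting argument is modelled on \cite{ribet1992}.

\begin{lemma}\label{s5:lem:lift}
There are a number field $F$ which splits $D$, and a homomorphism $\tilde\nu\colon\widetilde G\to(D\otimes F)^\times$ with open kernel, such that $\tilde\nu(-1)=-1$ and conjugation by $\tilde\nu(g)$ equals $\nu(g)$ for all $g\in\widetilde G$.
\end{lemma}

\begin{proof}
Let $\widetilde\Theta\subset(D\otimes\Qbar)^\times$ be generated by $\alpha/\sqrt2$, $\beta/\sqrt3$ and the group $\mu_\infty$ of scalar roots of unity. It is a central extension of $\Theta$ by $\mu_\infty$.
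The quotient of $\widetilde G\times_\Theta\widetilde\Theta$ by $(-1,-1)$ is a central extension of $G_\Q$ by the discrete group $\mu_\infty$.
It splits, since $H^2(G_\Q,\Q/\Z)=0$ by a theorem of Tate \cite[Theorem 4]{serre_weight_one}.
The preimage of a splitting is the graph of the required homomorphism.
\end{proof}

We allow ourselves to enlarge $F$ later.
The rule $g\mapsto\tilde\nu(g)^{-1}g$ defines an action of $\widetilde G$ on $\Lambda\otimes_{\Zhat}\Q_\ell\otimes_\Q F$.
This action commutes with $D\otimes F\cong M_2(F)$ and is trivial on $-1$.
Choosing an idempotent $\varepsilon\in D\otimes F$ of rank one, we obtain representations
\[
W_\ell=\varepsilon(\Lambda\otimes_{\Zhat}\Q_\ell\otimes_\Q F)=\bigoplus_{\lambda\mid\ell}W_\lambda
\]
of $G_\Q$, where $W_\lambda$ has dimension two over $F_\lambda$.
The projective representation attached to $W_\lambda$ is $\rho_\ell\circ s$.

For every place $v$ of $\Q$ the restriction $s|_{G_v}$ is induced by a point of $X(\Q_v)$. So there is a point $\tilde x_v\in\U(\Qbar_v)$ above it which is fixed by $G_v$ acting through $s$.
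Put $A_v=A_{\tilde x_v}$.
In the isogeny category we may form the abelian variety $\varepsilon(A_v\otimes F)$. It has dimension $[F:\Q]$, it carries an action of $F$, and its rational Tate modules are the $W_\ell$.

\begin{proposition}\label{s5:prop:local_varieties}
With this notation:
\begin{enumerate}[(i)]
\item Up to isogeny, $\varepsilon(A_v\otimes F)$ descends with its $F$-action to an abelian variety $B_v$ over $\Q_v$, in such a way that $V_\ell(B_v)=W_\ell|_{G_v}$ for all $\ell$. For finite $v$, the variety $B_v$ has potentially good reduction.
\item Each $W_\lambda$ is odd, unramified at almost all primes, and de Rham with the Hodge--Tate weights of an elliptic curve.
\end{enumerate}
\end{proposition}

\begin{proof}
The preimage of $G_v$ in $\widetilde G$ fixes $\tilde x_v$, so it acts on $A_v$ semilinearly over $\Qbar_v$. On an open subgroup this action comes from a model of $A_v$ over a finite extension of $\Q_v$.
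The maps $\tilde\nu(g)^{-1}g$ therefore form a descent datum on $\varepsilon(A_v\otimes F)$ in the isogeny category.
Such a datum is effective: the descended variety is the isogeny factor of a Weil restriction cut out by the averaging projector (cf.\ \cite[\S8]{ribet1992}).
The surface $A_v$ has good reduction, since $D$ cannot act on the rational character group of a torus of dimension one or two. This proves $(i)$.

Complex conjugation acts $F$-linearly on the homology of $B_\infty$, with eigenspaces of equal dimension, so $W_\lambda$ is odd.
The Lie algebra of $\varepsilon(A_\ell\otimes F)$ is free of rank one over $F\otimes\Qbar_\ell$, which gives the Hodge--Tate weights.
Finally, the image of $G_\Q$ in $\Aut(W_\lambda)$ has a torsion-free open normal subgroup.
For almost all primes $v$ the image of inertia at $v$ lies in this subgroup. It is finite by $(i)$, hence trivial.
\end{proof}

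\section{Rationality at supercuspidal primes}\label{s:rationality}

In this section we prove Theorem~\ref{s6:thm:rationality}, the general form of Theorem~\ref{s1:thm:rational_at_special}. We keep the notation of Section~\ref{s:surfaces}.

\begin{definition}
A prime $q$ is \emph{supercuspidal} for $s$ if, for some prime $\ell\ne q$, the preimage of $\rho_\ell(s(G_q))$ in $(D\otimes\Q_\ell)^\times$ is nonabelian.
\end{definition}

Equivalently, $G_q$ has nonabelian image in $\Aut(W_\lambda)$ for some $\lambda\nmid q$.

\begin{theorem}\label{s6:thm:rationality}
Let $X$ be a congruence curve and let $s\in\Sel(X)$ have a supercuspidal prime. Then there is a point $x_0\in X(\Q)$ such that $s_q=x_0$ for every supercuspidal prime $q$.
\end{theorem}

We start with a local isogeny theorem.

\begin{lemma}\label{s6:lem:local_isogeny}
Let $B$ and $B'$ be abelian varieties over $\Q_q$ of dimension $[F:\Q]$, with potentially good reduction and with actions of $F$ up to isogeny.
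Assume that $G_q$ acts on $V_\lambda(B)$ with nonabelian image for one $\lambda\nmid q$.
\begin{enumerate}[(i)]
\item The representation $V_\lambda(B)$ is absolutely irreducible for all $\lambda\nmid q$.
\item Let $\psi_\ell\colon V_\ell(B)\to V_\ell(B')$ be $F$-linear $G_q$-equivariant isomorphisms, given for all primes $\ell$ including $q$.
Then there is an $F$-linear quasi-isogeny $h\colon B\to B'$ over $\Qbar_q$ such that $\psi_\ell\in(F\otimes\Q_\ell)^\times\cdot V_\ell(h)$ for all $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k/\Q_q$ be a finite Galois extension over which both varieties have good reduction.
The group $\Gal(k/\Q_q)$ acts semilinearly on the special fibres $\overline B$ and $\overline B{}'$.
Let $H$ be the $F$-vector space of those $F$-linear elements of $\Hom(\overline B,\overline B{}')\otimes\Q$ which commute with this action.
We use Tate's theorem over finite fields, including its version for $q$-divisible groups \cite{tate1966,waterhouse_milne}. It gives
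\[
H\otimes_F F_\lambda=\Hom_{G_q}\bigl(V_\lambda(B),V_\lambda(B')\bigr)\qquad(\lambda\nmid q).
\]
It also identifies $H\otimes\Q_q$ with the space of $F$-linear equivariant maps $\overline B[q^\infty]\to\overline B{}'[q^\infty]$ in the isogeny category.

For $\lambda\nmid q$ the representation $V_\lambda(B)$ is semisimple, because it is so on $G_k$.
A two-dimensional semisimple representation with nonabelian image is absolutely irreducible.
So for $B'=B$ we have $\dim_FH=1$, and $(i)$ follows.

In the situation of $(ii)$ we again have $\dim_FH=1$. Let $\bar h$ be a basis.
For $\ell\neq q$ the map $\psi_\ell$ is an $(F\otimes\Q_\ell)^\times$-multiple of $\bar h$.
By Tate's theorem on $q$-divisible groups \cite[Theorem 4]{tate1967}, the map $\psi_q$ comes from a quasi-isogeny of $q$-divisible groups over the ring of integers of $k$.
Its reduction is invertible and lies in $H\otimes\Q_q$, so it equals $c\bar h$ with $c\in(F\otimes\Q_q)^\times$.
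Thus $c^{-1}\psi_q$ lifts the map induced by $\bar h$ on $q$-divisible groups.
By the Serre--Tate theorem \cite[Theorem 1.2.1]{katz} and Grothendieck's existence theorem, a nonzero integer multiple of $\bar h$ lifts to a homomorphism over the ring of integers of $k$. This gives $h$.
\end{proof}

The global input is the following case of the Fontaine--Mazur conjecture. It was completed by Pan, building on work of Kisin, Emerton, Skinner--Wiles, Khare--Wintenberger and others.

\begin{theorem}[{\cite[Theorem 1.0.4]{pan}}]\label{s6:thm:pan}
Let $\ell\ge5$. Consider a continuous irreducible odd representation of $G_\Q$ on $\Qbar_\ell^{\,2}$ which is unramified at almost all primes and de Rham at $\ell$ with distinct Hodge--Tate weights.
Then, up to twist, it is attached to a cuspidal eigenform.
\end{theorem}

\begin{lemma}\label{s6:lem:global_variety}
Assume that $s$ has a supercuspidal prime $q$. After enlarging $F$, there is an abelian variety $B$ over $\Q$ with an action of $F$ up to isogeny, together with $F$-linear $G_\Q$-equivariant isomorphisms $\psi_\ell\colon W_\ell\to V_\ell(B)$ for all $\ell$.
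\end{lemma}

\begin{proof}
Choose a place $\lambda$ of $F$ not dividing $6q$. By Lemma~\ref{s6:lem:local_isogeny}$(i)$ applied to $B_q$, the representation $W_\lambda$ is absolutely irreducible.
By Proposition~\ref{s5:prop:local_varieties} and Theorem~\ref{s6:thm:pan} it is attached to a newform of weight two.
Enlarging $F$ and taking the abelian variety of this newform with coefficients extended to $F$, we obtain $B$ with $V_\lambda(B)\cong W_\lambda$.

For almost all $v$ both $B_v$ and $B$ have good reduction at $v$. The $F$-linear traces of Frobenius on their Tate modules are then elements of $F$ which do not depend on the place of $F$, and they agree at $\lambda$.
By the Chebotarev density theorem, $W_{\lambda'}$ and $V_{\lambda'}(B)$ have the same character for every $\lambda'$.
The latter representation is absolutely irreducible \cite{ribet1977}, so the two are isomorphic.
\end{proof}

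The normal subgroup $G_0=\ker\tilde\nu\subset\widetilde G$ does not contain $-1$, so we may identify it with an open subgroup of $G_\Q$. It acts $\Oc$-linearly on $\Lambda$.
For $\tilde x\in\U(\Qbar)$, a model of $A_{\tilde x}$ over a number field gives a second action on $\Lambda$ of an open subgroup of $G_\Q$.
Let
\[
\Xi\subset\U(\Qbar)
\]
be the set of points for which the two actions agree on some open subgroup.
An element $g\in\widetilde G$ over $\sigma\in G_\Q$ induces an isomorphism ${}^\sigma\!A_{\tilde x}\to A_{g\tilde x}$, which acts on $\Lambda$ as $g$. Since $G_0$ is normal in $\widetilde G$, the set $\Xi$ is stable under $s(G_\Q)$.

\begin{lemma}\label{s6:lem:algebraic}
If $q$ is supercuspidal for $s$, then $\tilde x_q$ belongs to $\Xi$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{s6:lem:local_isogeny}$(ii)$ to $B_q$, to $B_{\Q_q}$ and to the maps $\psi_\ell$ of Lemma~\ref{s6:lem:global_variety}. We obtain a quasi-isogeny
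\[
h\colon\varepsilon(A_q\otimes F)\to B
\]
over $\Qbar_q$ such that each $\psi_\ell$ is an $(F\otimes\Q_\ell)^\times$-multiple of $V_\ell(h)$.
In particular $A_q$ is isogenous to an abelian subvariety of a power of $B_{\Qbar_q}$.
Subvarieties, isogenies and homomorphisms of abelian varieties over $\Qbar$ do not change under extension of the algebraically closed base field.
So $A_q$, its $\Oc$-action and $h$ are defined over $\Qbar$, and $\tilde x_q\in\U(\Qbar)$.

Choose a number field $L$ with $G_L\subset G_0$ over which all these objects are defined. We have two actions of $G_L$ on $W_\ell$.
Under $\psi_\ell$ both correspond to the action on $V_\ell(B)$: the first by the choice of $\psi_\ell$, and the second because $h$ is defined over $L$.
Both actions on $\Lambda$ commute with $\Oc$, and $W_\ell$ generates $\Lambda\otimes_{\Zhat}\Q_\ell\otimes_\Q F$ over $D\otimes F$. Hence they agree on $\Lambda$.
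\end{proof}

\begin{proof}[Proof of Theorem~\ref{s6:thm:rationality}]
By Lemma~\ref{s6:lem:algebraic} the set $\Xi$ is nonempty. Choose $\tilde x\in\Xi$ and put $A=A_{\tilde x}$.
The ring $R=\End_\Oc(A)$ is either $\Z$ or an order in an imaginary quadratic field.

Suppose first that $R=\Z$, and let $\tilde x'\in\Xi$.
By Faltings' isogeny theorem \cite{faltings}, the identity map of $\Lambda$ lies in $\Hom_\Oc(A,A_{\tilde x'})\otimes\Zhat$.
The group $\Hom_\Oc(A,A_{\tilde x'})$ is then infinite cyclic. A generator acts on $\Lambda$ by a scalar in $\Zhat^\times$, so it is an isomorphism.
Since $\Mc_{\Qbar}=[\U/\Delta_\Mc]$, this isomorphism is induced by an element $\delta\in\Delta_\Mc$ with $\delta\tilde x=\tilde x'$.
As $\delta$ acts on $\Lambda$ by a scalar, its image in $\Delta_\Tc$ lies in the kernel of $\rho$, hence in $\Delta_X$.
Thus all points of $\Xi$ have the same image $x_0\in X(\Qbar)$.
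The set $\Xi$ is stable under $s(G_\Q)$, so $x_0$ is rational. By Lemma~\ref{s6:lem:algebraic} we have $s_q=x_0$ at every supercuspidal prime.

Suppose now that $R\neq\Z$. We show that $s$ is geometric, which implies the theorem.
Choose a finite Galois extension $L/\Q$ containing $R$, with $G_L\subset G_0$, such that $A$ and its endomorphisms are defined over $L$ and the two actions of $G_L$ on $\Lambda$ agree.
Let $\ell$ be a prime which splits completely in $L$, is prime to $6\,{\rm disc}(R)$, and at which $A$ has good reduction.
Then $A[\ell^\infty]$ over $\Z_\ell$ is the product of a multiplicative group and an \'etale group.

Since $G_\ell\subset G_0$, the surface $A_\ell$ descends to $\Q_\ell$ with its $\Oc$-action, and it has the same Tate module $\Lambda$ as $A$, as an $\Oc[G_\ell]$-module.
So it has good reduction, and by \cite[Theorem 4]{tate1967} its $\ell$-divisible group is isomorphic to $A[\ell^\infty]$.
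Hence $A$ and $A_\ell$ are the canonical lifts of their ordinary reductions, and all endomorphisms of the reductions lift.
Tate's theorem over finite fields now gives
\[
\End_\Oc(A_\ell)\otimes\Zhat\cong R\otimes\Zhat ,
\]
so $\End_\Oc(A_\ell)\cong R$.
Only finitely many geometric points of $\Mc$ have endomorphism ring $R$.
Therefore the points $s_\ell$ lie in one finite subscheme of $X$ for almost all primes $\ell$ which split completely in $L$.
The places of $L$ above these primes have density one, and Lemma~\ref{s2:lem:finite_support} applies.
\end{proof}

\section{Application to the Section Conjecture}\label{s:application}

In this last section we show that $X_{a,b}$ is a congruence curve and that special primes are supercuspidal. We then prove the remaining theorems of Section~\ref{s:introduction}.

Let $\Tc'$ be the $z$-line with orbifold points of orders $6,2,6$ at $z=0,1,\infty$.
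The map $t=z+z^{-1}$ makes $\Tc'$ an \'etale double cover of $\Tc$.
Consider the function $z=-ax^6/b$ on $X_{a,b}$. It satisfies
\begin{equation}\label{s7:eq:z}
1-z=y^2/b,\qquad 1-z^{-1}=y^2/(ax^6).
\end{equation}
It defines a finite \'etale map $X_{a,b}\to\Tc'$, which is geometrically Galois with group $\mu_6\times\mu_2$.
The abelianization of the $(2,6,6)$ triangle group has order $12$, so $\Delta_{X_{a,b}}$ is the commutator subgroup of $\Delta_{\Tc'}$.

For $\ell=2,3$ let $\mathfrak P_\ell$ be the maximal ideal of the maximal order of the division algebra $D\otimes\Q_\ell$, and put
\[
H_\ell=(D\otimes\Q_\ell)^\times/\Q_\ell^\times(1+\mathfrak P_\ell)\cong(\F_{\ell^2}^\times/\F_\ell^\times)\rtimes\Z/2\Z .
\]
This is a dihedral group of order $2(\ell+1)$, in which units give rotations and uniformizers give reflections.
Let $\bar\rho_\ell\colon\Pi_\Tc\to H_\ell$ be the reduction of $\rho_\ell$.

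\begin{lemma}\label{s7:lem:level}
The curve $X=X_{a,b}$ is a congruence curve. Moreover, the restrictions of $\bar\rho_2$ and $\bar\rho_3$ to $\Pi_X$ factor through $G_\Q$, and:
\begin{enumerate}[(i)]
\item $\bar\rho_2$ cuts out the splitting field of $w^3-a/b$;
\item $\bar\rho_3$ cuts out $\Q(\sqrt{-3a},\sqrt{-3b})$, and takes values in a Klein four group $U\subset H_3$ generated by two reflections.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma$ is generated by elements $g_4$ and $g_6$ of orders $4$ and $6$ whose product has order two.
They are represented by $1+\zeta_4$ and $1+\zeta_6$ for suitable roots of unity $\zeta_4,\zeta_6\in D$; these representatives have reduced norms $2$ and $3$.
So in $H_2$ the element $g_4$ is a reflection and $g_6$ is a rotation of order three.
In $H_3$ the element $g_4$ is a rotation of order four, because $1+\sqrt{-1}$ generates $\F_9^\times$, and $g_6$ is a reflection.

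The group $\Delta_{\Tc'}$ is topologically generated by $g_6$ and $g_4g_6g_4^{-1}$, which generate inertia groups at $z=\infty$ and $z=0$ in some order.
Its image in $H_2$ is cyclic of order three, and its image in $H_3$ is a Klein four group $U$ generated by two reflections.
Its image in $H_2\times H_3$ is therefore abelian of order $12$, and the kernel is $\Delta_X$.
Since $\Delta_{\Tc'}$ is the preimage in $\Delta_\Tc$ of the rotations in $H_2$, the group $\Delta_X$ is the kernel of $(\bar\rho_2,\bar\rho_3)$ on $\Delta_\Tc$. Thus $X$ is a congruence curve.

The homomorphism $\bar\rho_2\colon\Pi_\Tc\to H_2\cong S_3$ defines a cubic cover of the $t$-line, simply branched at $\pm2$ and totally ramified at $\infty$.
Geometrically the only such cover is $t=w^3-3w$. It has no automorphisms, so the same equation holds over $\Q$.
The three roots are $\gamma+\gamma^{-1}$, where $\gamma^3=z=-(a/b)x^6$. This proves $(i)$.

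For $(ii)$, consider the decomposition group $\mathcal D\subset\Pi_{\Tc'}$ of the rational point $z=0$.
It acts on its inertia subgroup $I\cong\mu_6$ through the quadratic character $\chi$ of $\Q(\sqrt{-3})$.
The centralizer of $\rho_3(I)$ is the torus $\Q_3(\zeta_6)^\times/\Q_3^\times$.
So $\rho_3(\mathcal D)$ lies in the normalizer of this torus, and $\rho_3(g)$ lies in the torus exactly when $\chi(g)=1$.
As $\Q_3(\zeta_6)/\Q_3$ is ramified, the image of the torus in $H_3$ is $\bar\rho_3(I)$.
The other coset of the normalizer is represented by a unit $j$ with $j^2=-1$, and $j$ maps to the central rotation of $H_3$.
Hence $\bar\rho_3(\mathcal D)\subset U$. Since $\Pi_{\Tc'}=\Delta_{\Tc'}\mathcal D$, we get $\bar\rho_3(\Pi_{\Tc'})=U$.

The quotient $\Pi_{\Tc'}\to U/\bar\rho_3(I)$ is a quadratic character. It is ramified exactly at $z=1$ and $z=\infty$, and its value at $z=0$ is $\chi$.
So it corresponds to $\sqrt{-3(1-z)}$.
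The same argument at $z=\infty$ gives the character of $\sqrt{-3(1-z^{-1})}$.
These two characters generate the dual of $U$, and $(ii)$ follows from \eqref{s7:eq:z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{s1:thm:rational_at_special}]
By Theorem~\ref{s6:thm:rationality} and Lemma~\ref{s7:lem:level}, it is enough to show that a special prime $q$ is supercuspidal for $s$.

Suppose that $q\equiv5 \bmod 6$ and $3\nmid v_q(a/b)$, or that $q=3$ is special.
Then $w^3-a/b$ has Galois group $S_3$ over $\Q_q$. So $\bar\rho_2(s(G_q))=H_2$ is nonabelian, and $q$ is supercuspidal.

In the remaining cases $q\ne3$, and we claim that $\Q_q(\sqrt{-3a},\sqrt{-3b})$ has degree four over $\Q_q$.
For $q=2$ this is the definition.
Otherwise $q\equiv 5 \bmod 6$ and $v_q(a/b)$ is odd. By symmetry assume that $v_q(a)$ is odd and $v_q(b)$ is even.
The curve has the $\Q_q$-point $s_q$, and this forces $b$ to be a square in $\Q_q$. Since $-3$ is not a square modulo $q$, the claim follows.

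Therefore $\bar\rho_3(s(G_q))=U$.
The preimage of $\rho_3(s(G_q))$ in $(D\otimes\Q_3)^\times$ then contains a uniformizer and a unit whose residue is a square root of $-1$.
Their commutator is congruent to $-1$ modulo $\mathfrak P_3$, so again $q$ is supercuspidal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{s1:thm:section_conjecture}]
By the remark following Lemma~\ref{s2:lem:finite_support} we may assume that $X=X_{a,b}$. Let $E=E_{a^2b}$ and consider
\[
\pi\colon X\to E,\qquad (x,y)\mapsto(ax^2,ay).
\]
This is a double cover branched at $(0,\pm a\sqrt b)$. Since $b>0$ and $E(\R)$ is connected, it is really branched.
By the theorems of Gross--Zagier and Kolyvagin \cite{gross_zagier,kolyvagin}, the group $E(\Q)$ has rank at most one and the Tate--Shafarevich group of $E$ is finite.

Let $s\in\Sel(X)$. If the rank is zero, then $s$ is geometric by Lemmas~\ref{s2:lem:kummer} and~\ref{s2:lem:finite_support}.
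If the rank is one, Theorem~\ref{s1:thm:rational_at_special} gives a rational point $x_0$ which equals the local point of $s$ at both special primes. Then $s$ is the section of $x_0$ by Theorem~\ref{s1:thm:two_primes}.
The last two assertions of the theorem follow at once.
\end{proof}

We finish with explicit families.

\begin{corollary}\label{s7:cor:examples}
For every $d\in\Q^\times$ the curve $X\colon y^2=d^3x^6+5$ satisfies $\Sel(X)=X(\Q)$, and so does the curve $x^6+4y^6=5z^6$.
For infinitely many $d$ modulo squares, $X$ has a rational point with $xy\ne0$ and every nonzero quotient of its Jacobian has positive rank.
\end{corollary}

\begin{proof}
The primes $3$ and $5$ are special for $(d^3,5)$. The curve $E_{5d^6}\cong E_5$ has analytic rank one \cite{cremona}, and $(-1,2)$ is a point of infinite order on $E_5$.
So Theorem~\ref{s1:thm:section_conjecture} applies. The plane sextic maps to the curve with $d=-1$ by $(x:y:z)\mapsto(x/z,2y^3/z^3)$.

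If $(d,v)\in E_5(\Q)$, then $(1,v)\in X(\Q)$. The Jacobian of $X$ is isogenous to $E_5\times E_{25d^3}$, and $(5,5v)$ is a point of the second factor.
A nonzero rational torsion point of $E_k$ has $u^3/k\in\{0,-1,8\}$. Here $u^3/k=5/d^3$, so the point has infinite order.
The group $E_5(\Q)$ is infinite, while each curve $X$ has finitely many rational points. Hence infinitely many classes of $d$ modulo squares occur.
\end{proof}

The rank hypothesis holds for almost all curves in each family of quadratic twists. The next statement depends on two recent preprints.

\begin{corollary}
Let $k>0$ be an integer such that $w^3-k$ has Galois group $S_3$ over $\Q_q$ for two odd primes $q$.
Granting \cite{smith} and \cite{openai_converse}, there is a set of squarefree integers $m>0$ of relative density one such that, for all $d\in\Q^\times$, the curve $X\colon y^2=d^3x^6+km^3$ satisfies $\Sel(X)=X(\Q)$.
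\end{corollary}

\begin{proof}
The two primes are special for $(d^3,km^3)$, and the relevant elliptic quotient is the quadratic twist of $E_k$ by $m$.
By \cite{smith} its $2^\infty$-Selmer group has corank at most one for a set of $m$ of density one. By \cite{openai_converse} its analytic rank is then at most one, and Theorem~\ref{s1:thm:section_conjecture} applies.
\end{proof}

\end{document}
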